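\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Ell}{ell}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Polynomial decay in random media]{Optimal polynomial decay of damped waves in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the damped wave equation on an arbitrary closed manifold, with Gaussian noise of large finite smoothness $s$ in the leading coefficient, or of smoothness $s-2$ in the potential. We prove that, almost surely, every damping which is bounded below on some open set gives polynomial decay. On surfaces the rate is $t^{-1/(2s-1)}$, whatever the geometry and the damping. For random potentials this exponent cannot be improved.
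\end{abstract}

\maketitle

\section{Introduction}

A basic question about waves is how fast they lose energy when friction acts on only a part of the medium. Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $d\ge2$, and consider the equation
\begin{equation}\label{dw}
n(x)\,\partial_t^2u-\Delta u+q(x)u+b(x)\,\partial_tu=0,\qquad n>0,\quad q\ge0.
\end{equation}
We call $b$ a \emph{damping} if $0\le b\in L^\infty(M)$ and $b\ge c>0$ on a nonempty open set $\omega$. The equation defines a contraction semigroup $(T(t))_{t\ge0}$ on the Hilbert space of Cauchy data with squared norm $\int|\nabla u|^2+q|u|^2+n|\partial_tu|^2$, where constant $u$ are factored out if $q=0$. Its generator $A$ has compact resolvent and, by unique continuation, no imaginary spectrum. The decay of classical solutions is measured by $\|T(t)A^{-1}\|$.

If every ray meets $\omega$, the decay is exponential \cite{RT74}. With no such assumption one has the following result \cite{Le96}, \cite{Bu98}.

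\begin{theorem}[Lebeau, Burq]\label{lebeau}
Let $n=1$ and $q=0$. For every damping,
$$
\|T(t)A^{-1}\|=O(1/\log t),\qquad t\to\infty .
$$
\end{theorem}

Lebeau showed that this rate is attained, for instance on the sphere. Moreover, in a smooth medium a single non-resonant stable closed geodesic outside $\supp b$ rules out every polynomial rate, because of the quasimodes of \cite{Ra76}. Faster decay for all dampings has been established in special geometries, such as flat tori \cite{AL14} and Anosov surfaces \cite{DJN22}; see \cite{CST20}, \cite{DKP25} for further results. Polynomial rates are usually obtained from the resolvent criterion of \cite{BT10}, which sharpened \cite{BD08} and was extended in \cite{RSS19}. For \eqref{dw} it takes the following form \cite[Proposition 2.4]{AL14}.

\begin{theorem}[Borichev, Tomilov]\label{BT}
Let $\alpha>0$ and $L(\lambda)=-\Delta+q-\lambda^2n+i\lambda b$. Then $\|T(t)A^{-1}\|=O(t^{-1/\alpha})$ as $t\to\infty$ if and only if
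$$
\|L(\lambda)^{-1}\|_{L^2\to L^2}=O(\lambda^{\alpha-1}),\qquad\lambda\to+\infty .
$$
\end{theorem}

In this paper we ask which rate is \emph{typical} when the coefficients have many, but only finitely many, derivatives. Let $(e_j)$ be a real orthonormal basis of $L^2(M)$ with $-\Delta e_j=\lambda_j^2e_j$, let $\gamma_j$ be independent standard normal variables, and fix $\tau>0$, as small as we please. The Gaussian field
$$
V_s=\tau\sum_j(1+\lambda_j)^{-s-d/2}\gamma_je_j
$$
belongs almost surely to $C^r(M)$ for all $r<s$. Given smooth $n_0>0$ and $q_0\ge0$, we study two models:
$$
{\rm(I)}\quad n=n_0+V_s,\ \ q=q_0;\qquad\qquad
{\rm(II)}\quad n=n_0,\ \ q=q_0+V_{s-2},\ \ q_0>0 .
$$
Almost sure statements refer to the realizations with $n>0$ and $q\ge0$. These have positive probability, which tends to $1$ as $\tau\to0$. Throughout we assume that $s\ge70d^2$, a threshold which we have not tried to optimize.

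We prove (Theorem \ref{main}) that in both models, on every manifold, almost surely \emph{all} dampings give polynomial decay. On every surface,
\begin{equation}\label{rate}
\|T(t)A^{-1}\|=O\big(t^{-1/(2s-1)}\big),\qquad t\to\infty .
\end{equation}
In dimensions $d\ge3$ we get \eqref{rate} under a mild geometric condition which allows stable trapping, and the rate $t^{-1/(6s-3)}$ with no condition at all. For $d=2$ and $q_0=0$, model (I) is the ordinary damped wave equation of the random metric $ng$. Thus, in each conformal class, the metrics on which some damping fails to give polynomial decay form a null set. We also show (Theorem \ref{sharp}) that the exponent in \eqref{rate} is optimal in model (II). We do not prove optimality in model (I).

The exponent has a physical explanation. By Fermi's golden rule, the noise at the scale of the wavelength should deflect a wave of frequency $\lambda$ in a time of order $\lambda^{2s-1}$, and the deflected wave can reach $\omega$. The difficulty is that we need this for the worst initial state, at all frequencies, in a single realization of the medium. Hence every possible destructive interference has to be excluded. We do so by viewing a wave which is small on $\omega$ as a solution of an overdetermined random linear system. This point of view, and the use of small ball probabilities with a net, come from the work of Rudelson and Vershynin \cite{RV16} on eigenvectors of random matrices.

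The closest earlier result known to us is that of Lafontaine, Spence and Wunsch \cite{LSW21}: under arbitrary trapping, the cut-off scattering resolvent is polynomially bounded outside a small set of frequencies. Theorem \ref{BT}, however, allows no exceptional frequencies. Random perturbations have also been used to improve pointwise bounds for waves, as in \cite{ET13}.

We write $\|\cdot\|$ for the norm of $L^2(M)$, $\|\cdot\|_K$ for that of $L^2(K)$, and $E_\Lambda$ for the orthogonal projection onto the span of the $e_j$ with $\lambda_j\le\Lambda$. The letters $c,C$ stand for positive constants independent of the frequency. We always put
$$
h=1/\lambda,\qquad N=h^{1-d},\qquad\sigma=h^{s-1/2},
$$
and we denote by $k$ the integer with $s-3\le k<s-2$.

Section \ref{waves} is deterministic. There we construct many solutions of the stationary equation outside $\omega$. In Section \ref{clusters} we show that a random medium has few eigenvalues in any very short interval. The two facts are combined in Section \ref{decay} to prove the main theorem. Section \ref{optimal} contains the example which shows that \eqref{rate} is sharp.

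\section{Waves issuing from the damped region}\label{waves}

For a real $m\in C^k(M)$ set
$$
P_m=-h\Delta-h^{-1}m,\qquad p_m(x,\xi)=|\xi|^2-m(x),\qquad\Sigma_m=\{p_m=0\}.
$$
In this section $n\in C^k(M)$ is a fixed positive function. \emph{Rays} are the Hamiltonian trajectories of $p_n$ in $\Sigma_n$, and \emph{geodesics} are their projections to $M$, that is, the geodesics of $ng$. For a nonempty open set $\omega$, let $G_n(\omega)$ be the union of all geodesic segments with both endpoints in $\omega$. This set is open.

\begin{lemma}\label{geom}
There is an open set $\omega'$ such that $\overline{\omega'}\subset G_n(\omega)$ and $G_n(\omega')=M$. If $d=2$, then every geodesic meets $G_n(\omega)$.
\end{lemma}

\begin{proof}
Let $O\subset\Sigma_n$ be the open set of points whose forward ray passes over $\omega$. It projects onto $M$. Let $O'$ be the invariant set of points whose ray passes over $\omega$ at arbitrarily large negative times. By Poincar\'e recurrence, $O\setminus O'$ has Liouville measure zero. Since $O\cap O'$ projects into $G=G_n(\omega)$, the set $G$ is dense. In normal coordinates at any point $x$, the open dense sets $G$ and $-G$ intersect, so $x\in G_n(G)$. Compactness now gives $\omega'$.

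Let $d=2$ and let $\gamma$ be a geodesic. Choose a point of $O$ over $\gamma$ whose direction is transversal to $\gamma$. The nearby points of $\Sigma_n$ over $\gamma$ form a local cross-section of the flow contained in $O$. A small flow box around it meets $O'$. By invariance, so does the cross-section.
\end{proof}

In the rest of the section $P=P_m$. All estimates are uniform for small $h$ and for $m$ in an open $C^k$-neighbourhood $\UU$ of $n$, which is shrunk finitely many times.

By a \emph{cut-off} we mean a semiclassical pseudodifferential operator $X$ with smooth symbol and compact microsupport $\WF(X)$. Its elliptic set is $\Ell(X)$; see \cite[Appendix E]{DZ19}. The leading order formulas of the calculus involve only $O(d)$ derivatives, so they apply to symbols built from $m$. We need one fact of higher order. If $X_1$ is a cut-off, $X_2$ or $I-X_2$ is a cut-off, and $\WF(X_1)\cap\WF(X_2)=\emptyset$, then
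\begin{equation}\label{pseudo}
\|X_1PX_2\|+\|X_2PX_1\|\le Ch^{k-1}.
\end{equation}
Indeed, a partition of unity reduces this to the case where the microsupports are separated either in $x$ or, in a chart, in $\xi$. The first case is clear. In the second, $m$ is locally within $O(h^k)$ of a function with Fourier support in $\{|\xi|\le\e/h\}$, and for small $\e$ this function contributes $O(h^\infty)$.

The next lemma is the usual propagation estimate, with the remainder allowed by the smoothness of $m$.

\begin{lemma}\label{prop}
Let $X,Y,Z$ be cut-offs with $\WF(X)\subset\Ell(Z)$. Suppose that each point of $\WF(X)\cap\Sigma_n$ is joined to $\Ell(Y)$, forwards or backwards, by a ray in $\Ell(Z)$. Then
\begin{equation}\label{propest}
\|Xu\|\le C\big(\|ZPu\|+\|Yu\|+h^{k-1}\|u\|\big),\qquad u\in H^2(M).
\end{equation}
Moreover, for every $f\in L^2(M)$ there are $y_1,y_2,y_3$ of norm at most $C\|f\|$ with
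\begin{equation}\label{solve}
Xf=PZ^*y_1+Y^*y_2+h^{k-1}y_3 .
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{propest} with the remainder $h\|u\|$. We may assume that $X=\Op(a)$, where $a$ has small support. Off $\Sigma_n$ we use the ellipticity of $p_m$. Near $\Sigma_n$, let $a_t$ be the transport of $a$ by the Hamiltonian flow of $p_m$. Then
$$
\frac d{dt}\,e^{itP}\Op(a_t)u=e^{itP}\big(i\Op(a_t)Pu+O(h)u\big).
$$
For $m$ close to $n$, the support of $a_t$ stays in $\Ell(Z)$ until it lies in $\Ell(Y)$. Integration and ellipticity give the claim.

Let $\mathcal O$ be the open set of points of $\Ell(Z)$ which lie off $\Sigma_n$ or are joined to $\Ell(Y)$ by a ray in $\Ell(Z)$. Choose cut-offs $Y_1,Z_1$ with microsupports in $\mathcal O\cap\Ell(Y)$ and $\mathcal O$ respectively, such that $X,Y_1,Z_1$ satisfy the hypothesis of the lemma. Choose $X'$ with microsupport in $\mathcal O$ and equal to $I$ near the microsupports of $X,Y_1,Z_1$. The estimate just proved, applied to $X'u$, and \eqref{pseudo} give
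$$
\|Xu\|\le C\big(\|ZPu\|+\|Yu\|+h\|X'u\|+h^{k-1}\|u\|\big).
$$
Since $X',Y,Z$ again satisfy the hypothesis, $k$ repetitions prove \eqref{propest}. Finally, \eqref{solve} follows from \eqref{propest} for $X^*$ by the Hahn--Banach theorem.
\end{proof}

We also use Sogge's spectral cluster estimate, proved for $C^{1,1}$ coefficients by Smith \cite{Sm06}. It says that for $p=2(d+1)/(d-1)$ the spectral projection of $(-m^{-1}\Delta)^{1/2}$ to $[j,j+1)$ has norm at most $C(1+j)^{1/p}$ from $L^2$ to $L^p$. Summing over $j$ by the Cauchy--Schwarz inequality, we get
$$
\|f\|_{L^p}\le Ch^{-1/p}(\|f\|+\|Pf\|),\qquad f\in H^2(M).
$$
Let $R$ be fixed, $v\in\Ran E_{R/h}$, and $\|v\|+\|Pv\|\le1$. Then
\begin{equation}\label{bil}
\|v\|_{L^\infty}^2+\|h\nabla v\|_{L^\infty}^2\le CN,\qquad
\|fv\|^2\le CNh^{1/2}(\|f\|+\|Pf\|)^2 .
\end{equation}
The first bound follows from Bernstein's inequality. For the second, use $\|fv\|\le\|f\|_{L^p}\|v\|_{L^{d+1}}$, and estimate the last factor by interpolation between $L^2$ and $L^6$ if $d=2$, and by Bernstein's inequality if $d\ge3$.

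We now show that waves with sources in $\omega$ can be focused near any point of $G_n(\omega)$ as strongly as \eqref{bil} permits.

\begin{lemma}\label{focus}
Let $K\subset G_n(\omega)$ be compact. There is $R$ such that for every $x\in K$ one can find a real $v\in\Ran E_{R/h}$ with
$$
\|v\|+\|Pv\|\le C,\qquad\|Pv\|_{M\setminus\omega}\le Ch^{k-1},\qquad\max_{B(x,Ch)}|v|\ge c\sqrt N .
$$
\end{lemma}

\begin{proof}
It suffices to treat $x$ near a fixed $x_0\in K$. Take a ray $\rho(t)$, $t_-\le t\le t_+$, with $t_-<0<t_+$, whose endpoints lie over $\omega$ and for which $\rho_0=\rho(0)$ lies over $x_0$. We may assume that $\rho(t)\ne\rho_0$ for $t\neq0$: on a periodic ray, take $|t_\pm|$ smaller than the period. Let $Y$ be a cut-off which is elliptic at both endpoints and has its kernel supported in $\omega\times\omega$.

Choose coordinates $(z_1,z')$ centred at $x_0$ with $\partial_{\xi_1}p_n(\rho_0)\ne0$. For $\eta$ near $\xi'(\rho_0)$, let $\varphi(z,\eta)$ be the local solution of $p_m(z,\partial_z\varphi)=0$, $\varphi(0,z',\eta)=z'\cdot\eta$, with $(z,\partial_z\varphi)$ near $\rho_0$. Let $a>0$ solve the first transport equation, with $a=1$ for $z_1=0$. Then $P(ae^{i\varphi/h})=-h(\Delta a)e^{i\varphi/h}$. Put
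$$
v_0(z)=\sqrt N\chi(z)\int e^{i(\varphi(z,\eta)-\varphi(x,\eta))/h}a(z,\eta)\beta(\eta)\,d\eta ,
$$
where $\chi$ is a bump function equal to $1$ on a ball $B$ centred at $x_0$, and $\beta\ge0$ is a bump function of integral $1$, to be chosen later. H\"ormander's $L^2$ estimate for oscillatory integrals with nondegenerate phase \cite[Theorem 2.1.1]{So93}, applied on the slices $z_1=\mathrm{const}$, gives $\|v_0\|\le C$ and $\|Pv_0\|_B\le Ch$. Also $v_0(x)\ge c\sqrt N$.

Take cut-offs $X_0,X_1,X_2$ with kernels supported in $B\times B$ and microsupports close to $\rho_0$, such that $X_2=I$ near $\rho_0$, $X_0=I$ near $\WF(X_2)$, and $X_1=I$ near $\WF(X_0)$. Let $f=PX_0v_0$. Since $[P,X_0]=O(1)$ and by \eqref{pseudo},
$$
\|f\|\le C,\qquad\|X_2f\|\le Ch,\qquad f=(X_1-X_2)f+X_1X_2f+O(h^{k-1}).
$$
Every point of $\Sigma_n$ close to $\rho_0$ is joined to $\Ell(Y)$ both forwards and backwards. If the point differs from $\rho_0$, one of these two rays avoids $\rho_0$. Hence we can apply \eqref{solve} to $(X_1-X_2)f$ with a cut-off $Z$ such that $\rho_0\notin\WF(Z)$. We also apply it to $X_1(X_2f)$, with no restriction on $Z$. Let $v_1,v_2$ be the resulting functions $Z^*y_1$, and put $v=X_0v_0-v_1-v_2$. Then $\|v_2\|\le Ch$, and $v$ satisfies the first two required bounds. For large $R$, replacing $v$ by $E_{R/h}v$ changes it by $O(h^\infty)$ in every Sobolev norm.

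Choose a cut-off $X_3$, equal to $I$ near $\rho_0$, with microsupport so small that $X_3v_1=O(h^\infty)$ and $X_3(I-X_0)=O(h^\infty)$. This choice does not depend on $\beta$. If $\supp\beta$ is close enough to $\xi'(\rho_0)$ and $x$ is close enough to $x_0$, then $(X_3v_0)(x)=v_0(x)+o(\sqrt N)$. Moreover, $\|X_3v_2\|_{L^\infty}\le Ch^{1-d/2}=o(\sqrt N)$. Thus $|(X_3v)(x)|\ge c\sqrt N$. The kernel of $X_3$ is bounded by $Ch^{-d}(1+\dist(x,z)/h)^{-d-1}$, and $|v|\le C\sqrt N$ by \eqref{bil}. This gives the third bound. It remains to take the real or the imaginary part of $v$.
\end{proof}

With $K$ and $R$ as above, let $\HH$ be the space of real functions in $\Ran E_{R/h}$, equipped with the norm
$$
\|v\|_\HH^2=\|v\|^2+\|Pv\|^2+h^{2-2k}\|Pv\|^2_{M\setminus\omega}.
$$
Its dimension is at most $Ch^{-d}$.

\begin{lemma}\label{cov}
There is $R'$ with the following property. If $f\in H^2(M)$ is real, supported in $K$, and $\|Pf\|\le h^{-1/20}\|f\|$, then the operator $S_f:\HH\to L^2(M)$, $S_fv=E_{R'/h}(fv)$, satisfies
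$$
\|S_f\|_{HS}^2\ge cN\|f\|^2,\qquad\|S_f\|^2\le CNh^{2/5}\|f\|^2 .
$$
\end{lemma}

\begin{proof}
The second bound follows from \eqref{bil}. Let $\|f\|=1$, let $(v_j)$ be an orthonormal basis of $\HH$, and put
$$
\ell(x)=\sum_jv_j(x)^2=\max\{v(x)^2:\|v\|_\HH\le1\}.
$$
By \eqref{bil}, $\ell+\sum_j|h\nabla v_j|^2\le CN$. By Lemma \ref{focus} and the gradient bound in \eqref{bil}, each ball of radius $Ch$ contains a ball of radius $ch$ lying in $\Omega=\{\ell\ge cN\}\cup(M\setminus K)$.

The Logvinenko--Sereda theorem (see \cite{Ko01}) says that a function on $\R^d$ with Fourier support in $\{|\xi|\le C/h\}$ has a fixed proportion of its $L^2$ norm on any set with this property. By ellipticity, the localizations of $f$ to charts are within $o(1)$ of such functions. Hence $\|f\|_\Omega\ge c$, and
$$
\sum_j\|fv_j\|^2=\int f^2\ell\ge cN .
$$
On the other hand $\|h\nabla f\|\le C$, so
$$
\sum_j\|(I-E_{R'/h})(fv_j)\|^2\le R'^{-2}\sum_j\|h\nabla(fv_j)\|^2\le CN/R'^2 .
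$$
It suffices to take $R'$ large.
\end{proof}

\section{Clusters of eigenvalues}\label{clusters}

From now on $(n,q)$ is given by (I) or (II), and
$$
P=h(-\Delta+q-\lambda^2n)=P_{n-h^2q},\qquad w=h^{k-d-5}.
$$
The random part of $P$ is the multiplication by $\pm\sum a_j\gamma_je_j$. In both models
\begin{equation}\label{aj}
a_j\ge\tau h(1+\lambda_j)^{-s-d/2}\ \text{ for all }j,\qquad
a_j\ge c_R\,\sigma N^{-1/2}\ \text{ if }\lambda_j\le R/h .
\end{equation}
We use twice the following elementary fact. If the covariance of a Gaussian field dominates that of a finite-dimensional Gaussian field $W$, then the first field has the law of the sum of $W$ and an independent field.

Let $r=h^{1-1/(4d)}$. Fix a partition of unity $(\psi_i)_{1\le i\le I}$ with $I\le Cr^{-d}$, $\psi_i\ge0$ and $|\nabla^j\psi_i|\le C_jr^{-j}$, such that $\psi_i$ is supported in a ball $B_i$ of radius $r$ and the balls $2B_i$ have bounded overlap.

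\begin{lemma}\label{split}
Let $\|m\|_{L^\infty}\le C$, and let $\mathcal E$ be the spectral subspace of $P_m$ for a subinterval of $[-1,1]$. If $h$ is small and $\dim\mathcal E>h^{-1/3}/2$, then there are $i$ and unit vectors $u_1,u_2\in\mathcal E$ with
\begin{equation}\label{osc}
\langle\psi_iu_1,u_1\rangle-\langle\psi_iu_2,u_2\rangle\ge h^d .
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha_i$ and $\beta_i$ be the averages of $\langle\psi_iu,u\rangle$ and $\|h\nabla u\|_{2B_i}^2$ over an orthonormal basis of $\mathcal E$. Then $\sum\alpha_i=1$ and $\sum\beta_i\le C_1$. So for some $i$ we have $\alpha_i\ge1/(3I)$ and $\beta_i\le3C_1\alpha_i$. Choose $u_1$ with $\langle\psi_iu_1,u_1\rangle\ge\alpha_i$.

On a subspace of $\mathcal E$ of at least half its dimension, $\|h\nabla u\|^2_{2B_i}\le2\beta_i\|u\|^2$. Cover $B_i$ by $C_\e(r/h)^d=C_\e h^{-1/4}$ non-overlapping coordinate cubes of side $\e h$. The subspace contains a unit vector $u_2$ with mean zero on each cube. By Poincar\'e's inequality, $\langle\psi_iu_2,u_2\rangle\le C\e^2\alpha_i\le\alpha_i/2$ for a small fixed $\e$. Finally, $\alpha_i/2\ge cr^d\ge h^d$.
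\end{proof}

The next proof is a quantitative use of the fact that a convex function on the plane has a two-dimensional subdifferential at only countably many points; compare \cite{AAC92}.

\begin{proposition}\label{dos}
Almost surely, for all large $\lambda$, the operator $P$ has at most $h^{-1/3}$ eigenvalues in $[-2w,2w]$.
\end{proposition}

\begin{proof}
We may work on the event where $|n|$ and $|q|$ are bounded by a given constant. Then $P$ has at most $Ch^{-d}$ eigenvalues below $1$. Fix $h$ and $i$. Since $\|\psi_i\|_{H^{s+d/2}}\le Cr^{-s}$, by \eqref{aj} we can write, in law,
$$
P=P(t):=P'+t_0+t_1\psi_i,
$$
where $P',t_0,t_1$ are independent and $t_0,t_1$ are normal with standard deviations $ch$ and $chr^s$. Fix $P'$. Let $\mathcal B$ be the set of $t\in\R^2$ for which $P(t)$ has at most $Ch^{-d}$ eigenvalues below $1$, and \eqref{osc} holds for two unit vectors in its spectral subspace for $[-4w,4w]$. Put
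$$
\Phi(t)=\max\{-\tr(XP(t)):\ 0\le X\le I,\ X\text{ of finite rank}\}.
$$

For $t\in\mathcal B$, let $X_0$ be the spectral projection of $P(t)$ to $(-\infty,-4w)$, and let $X_j=X_0+u_j\otimes u_j$, $j=1,2$. Each of these three operators attains the maximum up to an error $\e=Ch^{-d}w$. Therefore
\begin{equation}\label{sub}
\Phi(t')\ge\Phi(t)-\e+y\cdot(t'-t),\qquad t'\in\R^2,
\end{equation}
for all $y$ in the triangle with vertices $-(\tr X_j,\tr X_j\psi_i)$. This triangle has area at least $h^d/2$ and sides at most $2$, and it lies within $Ch^{-d}$ of the origin. Hence it contains a disc of radius $\rho=h^d/12$ centred at one of $Ch^{-4d}$ points of $\rho\Z^2$.

If $t,t'\in\mathcal B$ give the same centre, then adding \eqref{sub} to the symmetric inequality, with optimal choices of $y$, we get $|t-t'|\le\e/\rho$. So $\mathcal B$ has area at most $Ch^{-8d}w^2$, and probability at most $Ch^{-8d-2}r^{-s}w^2$.

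We sum over $i$, and over a grid with spacing comparable to $wh$ in a dyadic interval of frequencies. Since $w\le h^{s-d-8}$, the total probability is at most
$$
Ch^{-9d-4}r^{-s}w\le Ch^{s/(4d)-10d-12}\le Ch^3 .
$$
By Lemma \ref{split} and the Borel--Cantelli lemma, almost surely $P$ has at most $h^{-1/3}/2$ eigenvalues in $[-4w,4w]$ at all large grid points. Between neighbouring grid points the operator $\lambda P$ changes by $O(w)$ in norm, and the claim follows.
\end{proof}

\section{Decay in random media}\label{decay}

We first add noise at the scale of the wavelength to a fixed medium. By Lemma \ref{cov}, a wave which is small on $\omega$ must satisfy at least $ch^{-2/5}$ effectively independent random equations. By Proposition \ref{dos}, it depends on at most $h^{-1/3}$ parameters.

\begin{proposition}\label{key}
Let $n_*\in C^k(M)$ be positive, and let $K\subset G_{n_*}(\omega)$ be compact. There are an open neighbourhood $\UU$ of $n_*$ in $C^k(M)$ and $R',c_1>0$ with the following property. Let $m\in\UU$, and suppose that the spectral projection $Q$ of $P_m$ to $[-w,w]$ has rank at most $h^{-1/3}$. Let $h^s\le\mu\le1$, let $\tau_1\in(0,1]$ be fixed, and put
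$$
W=\tau_1\mu\sigma N^{-1/2}\sum_{\lambda_j\le2R'/h}\gamma_je_j .
$$
Then with probability $1-O(h^\infty)$, uniformly in $m$ and $\mu$, we have $\|W\|_{L^\infty}\le\mu h^{s-5/4}$, and
$$
\|(P_m+W)u\|+\|u\|_\omega>\delta:=c_1\tau_1\mu^2\sigma
$$
for all real $u\in H^2(M)$ with $\|u\|=1$ and $\|u\|_K\ge\mu$.
\end{proposition}

\begin{proof}
Take a compact set $K'\subset G_{n_*}(\omega)$ containing $K$ in its interior, and let $\UU,\HH,R'$ be given by Section \ref{waves} for $K'$. The variance of $W(x)$ is at most $C\mu^2h^{2s-2}$, and by Bernstein's inequality $\|W\|_{L^\infty}$ is controlled by the values of $W$ at $Ch^{-d}$ points. This gives the bound on $W$ with the required probability. Suppose that this bound holds and that $u$ violates the second assertion. We may assume that $c_1\le1$.

\emph{Reduction to $\Ran Q$.} We have $\|P_mu\|\le2\mu h^{s-5/4}$. So $u_0=Qu$ satisfies
$$
\|u-u_0\|\le\|P_mu\|/w\le\mu h^{d+5},\qquad\|W(u-u_0)\|=o(\delta).
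$$
In particular, $u_0$ belongs to the non-random set
$$
\mathcal S=\{u_0\in\Ran Q\text{ real}:\ \|u_0\|\le1,\ \|u_0\|_K\ge\mu/2,\ \|P_mu_0\|\le\mu\}.
$$
For $v\in\HH$ put $r_v=1_{M\setminus\omega}P_mv$ and $\tilde v=v-P_m^{-1}(I-Q)r_v$. Then
\begin{equation}\label{tilde}
\|\tilde v-v\|\le h^{d+4}\|v\|_\HH,\qquad P_m\tilde v=1_\omega P_mv+Qr_v .
\end{equation}
Pairing $(P_m+W)u$ with $\tilde v$, we see that the functional
$$
\Lambda_{u_0}(v)=\langle Wu_0,\tilde v\rangle+\langle u_0,r_v\rangle
$$
has norm at most $3\delta$ on $\HH$. The linear map $u_0\mapsto\Lambda_{u_0}$ has norm at most $1$. Hence $\|\Lambda_{u_0}\|\le4\delta$ for some point $u_0$ of a fixed $\delta$-net in $\mathcal S$. We may take a net with at most $\exp(Ch^{-1/3}\log(1/h))$ points. It therefore suffices to prove that
\begin{equation}\label{ball}
\mathbb P(\|\Lambda_{u_0}\|\le4\delta)\le\exp(-ch^{-2/5})\qquad\text{for each fixed }u_0\in\mathcal S .
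\end{equation}

\emph{The covariance.} The functional $\Lambda_{u_0}$ is a non-centred Gaussian vector in $\HH^*\cong\HH$. Its covariance is $\tau_1^2\mu^2\sigma^2N^{-1}S^*S$, where $Sv=E_{2R'/h}(u_0\tilde v)$.

Fix $J\ge50s$ and smooth functions $0\le\chi_0,\dots,\chi_J\le1$ supported in $K'$, with $\chi_0=1$ on $K$ and $\chi_{j+1}=1$ near $\supp\chi_j$. Since $h^s/2\le\|\chi_ju_0\|\le1$, for some $j<J$ we have $\|\chi_{j+1}u_0\|\le2h^{-1/50}\|\chi_ju_0\|$. Let $f=\chi_ju_0$. Then $\|f\|\ge\mu/2$, and Caccioppoli's inequality gives
$$
\|P_mf\|\le C(\|P_mu_0\|+\|\chi_{j+1}u_0\|)\le h^{-1/20}\|f\|.
$$
Put $S'=E_{R'/h}\chi_jS$, so that $S'^*S'\le S^*S$. As operators from $L^1$ to $L^2$,
$$
E_{R'/h}\chi_j(I-E_{2R'/h})=O(h^\infty),\qquad E_{R'/h}=O(h^{-d/2}).
$$
Hence \eqref{tilde} gives $\|S'-S_f\|\le Ch^{d/2+4}\|f\|$, and so $\|S'-S_f\|_{HS}\le Ch^4\|f\|$. By Lemma \ref{cov}, the covariance of $\Lambda_{u_0}$ dominates an operator $D\ge0$ with
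$$
\tr D\ge c\,\tau_1^2\mu^4\sigma^2,\qquad\tr D\ge ch^{-2/5}\|D\|.
$$

\emph{The small ball estimate.} Let $\beta=1/(2\|D\|)$. Whatever the mean of $\Lambda_{u_0}$,
$$
\mathbb E\exp(-\beta\|\Lambda_{u_0}\|^2)\le\det(I+2\beta D)^{-1/2}\le\exp(-\beta\tr D\,\log2).
$$
By Markov's inequality, $\|\Lambda_{u_0}\|^2\le\frac14\tr D$ with probability at most $\exp(-\tr D/(5\|D\|))$. For small $c_1$ this proves \eqref{ball}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $s\ge70d^2$. In each of the models {\rm(I)} and {\rm(II)}, the following holds almost surely for all nonempty open sets $\omega\subset M$. Put $\nu=1$ if every geodesic of $ng$ meets $G_n(\omega)$, which is always the case for $d=2$, and put $\nu=3$ otherwise.
\begin{enumerate}
\item[(a)] For all large $\lambda$ and all $u\in H^2(M)$,
$$
\|u\|\le C\lambda^{\nu(s-1/2)}\big(\lambda^{-1}\|(-\Delta+q-\lambda^2n)u\|+\|u\|_\omega\big).
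$$
\item[(b)] For every damping $b$ with $b\ge c>0$ on $\omega$,
$$
\|T(t)A^{-1}\|=O\big(t^{-\frac1{\nu(2s-1)}}\big),\qquad t\to\infty .
$$
\end{enumerate}
The constants depend on the realization, on $\omega$, and in {\rm(b)} on $b$.
\end{theorem}

\begin{proof}
We first show that almost surely, for every $\omega$ and every compact $K\subset G_n(\omega)$, there is $c>0$ such that for all small $h$ and all real $u$,
\begin{equation}\label{local}
\|Pu\|+\|u\|_\omega\ge c\sigma\|u\|_K^2\qquad\text{if }\|u\|=1\text{ and }\|u\|_K\ge h^{s-1/4}.
\end{equation}
By compactness it suffices to consider finite unions $\omega$ of balls from a countable base, and finite unions $K$ of their closures. For such a pair, the set of positive $n_*\in C^k(M)$ with $K\subset G_{n_*}(\omega)$ is covered by countably many neighbourhoods $\UU$ from Proposition \ref{key}. So we fix $\omega,K,\UU$ and consider the realizations with $n\in\UU$.

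Fix $h$ and a power of two $\mu\in[h^s,1]$. By \eqref{aj}, for a small constant $\tau_1$ we can write $P=P_m+W$ in law, where $W$ is as in Proposition \ref{key} and $m=n-h^2q+hW$ is independent of $W$. Consider the event that $\UU$ contains the $C^k$-ball of radius $h$ about $n-h^2q$, and that $P$ has at most $h^{-1/3}$ eigenvalues in $[-2w,2w]$. On this event, $m$ satisfies the hypotheses of Proposition \ref{key} whenever $\|W\|_{L^\infty}\le h^{s-5/4}$, because then $\|hW\|_{C^k}<h$ and $\|W\|_{L^\infty}<w$. Conditioning on $m$, we find that the probability that the event occurs while the conclusion of that proposition fails is $O(h^\infty)$.

We sum over $\mu$ and over a grid of frequencies with spacing comparable to $\lambda^{-3s-1}$. By Proposition \ref{dos} and the Borel--Cantelli lemma, almost surely on $\{n\in\UU\}$ the lower bound of Proposition \ref{key} holds for $P$ at all large grid points and for all our $\mu$. Passing to the nearest grid point multiplies $\|Pu\|$ by at most $2$ and adds $O(h^{3s+1})=o(\mu^2\sigma)$. This proves \eqref{local}.

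To prove (a), we may assume that $u$ is real and $\|u\|=1$. Let $\nu=1$. By compactness there is a compact set $K\subset G_n(\omega)$ whose interior meets every geodesic. Lemma \ref{prop} and the ellipticity of $P$ off $\Sigma_n$ give $\|Pu\|+\|u\|_K\ge c$. Together with \eqref{local}, this yields $\|Pu\|+\|u\|_\omega\ge c\sigma$.

In general, take $\omega'$ from Lemma \ref{geom} and put $K=\overline{\omega'}$. The case just proved applies to $\omega'$, so $\|Pu\|+\|u\|_K\ge c\sigma$. Now \eqref{local} yields $\|Pu\|+\|u\|_\omega\ge c\sigma^3$.

To prove (b), let $(P+ib)u=f$. Then $\|\sqrt b\,u\|^2\le\|f\|\|u\|$, and by (a),
$$
\sigma^\nu\|u\|\le C\big(\|f\|+\|\sqrt b\,u\|\big)\le C\big(\|f\|+\|f\|^{1/2}\|u\|^{1/2}\big).
$$
Hence $\|u\|\le C\sigma^{-2\nu}\|f\|$. Since $L(\lambda)=\lambda(P+ib)$, we get $\|L(\lambda)^{-1}\|\le C\lambda^{\nu(2s-1)-1}$, and Theorem \ref{BT} completes the proof.
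\end{proof}

\begin{remark}
Let $d=2$ and $q_0=0$ in model (I). By (a), almost surely \emph{all} high-frequency Laplace eigenfunctions of the metric $ng$ satisfy $\|u\|_\omega\ge c_\omega\lambda^{1/2-s}\|u\|$ on every nonempty open set $\omega$. On the round sphere, by contrast, $\|u\|_\omega/\|u\|$ can be exponentially small.
\end{remark}

\begin{remark}
The property $G_n(\omega)=M$ is stable under $C^2$-small perturbations of $n$, and it holds whenever all geodesics are closed. So for a given $\omega$ we have $\nu=1$ for all media close to the round sphere of any dimension. We do not know whether one can always take $\nu=1$ when $d\ge3$.
\end{remark}

\section{Optimality of the exponent}\label{optimal}

Let $S$ be the cylinder $(-\pi/2,\pi/2)\times(\R/2\pi\Z)$ with the metric $dr^2+\frac12\cos^2r\,d\theta^2$. Let $M$ be any smooth closed surface containing an isometric copy of the band $\{|r|<1\}$. Let $0\le b\le1$ be a smooth function which vanishes near $r=0$, depends only on $r$ in the band, and equals $1$ outside $\{|r|<1/2\}$.

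\begin{theorem}\label{sharp}
Consider model {\rm(II)} on $M$ with $n_0=1$ and $q_0=1/4$. There is $\e_0>0$ such that, almost surely on the event $\|V_{s-2}\|_{L^\infty}\le\e_0$, which has positive probability,
$$
\limsup_{t\to\infty}t^{1/\alpha}\|T(t)A^{-1}\|=\infty\qquad\text{for every }0<\alpha<2s-1 .
$$
\end{theorem}

\begin{proof}
We construct an approximate solution on $S$ and then transfer it to $M$. On $S$ put $B=\sqrt b$, extended by $1$, and $V=\chi(r)V_{s-2}$. Here $0\le\chi\le1$ is smooth, supported in $(-1,1)$, and equal to $1$ on $[-3/4,3/4]$.

\emph{The unperturbed spectrum.} The space $L^2(S)$ has an orthonormal basis of functions
$$
\phi_{lj}=c_{lj}\,e^{il\theta}(\cos r)^{\sqrt2|l|}\,C_j^{(\sqrt2|l|+1/2)}(\sin r),\qquad l\in\Z,\ j\ge0,
$$
where $C_j^{(\cdot)}$ are the Gegenbauer polynomials. They are eigenfunctions of $L_0=-\Delta+1/4$ with eigenvalues $\kappa_{lj}^2$, where $\kappa_{lj}=\sqrt2|l|+j+1/2$. For a large integer $l_0$ put $\kappa=\kappa_{l_00}$ and $\delta_{lj}=|\kappa_{lj}^2-\kappa^2|$. Let $\mathcal F$ be the span of $\phi_{\pm l_0,0}$, and let $\Pi$ be the orthogonal projection onto $\mathcal F$. Since $\dist(\sqrt2\,i,\Z)\ge c/i$ for integers $i\ge1$, all the other basis functions satisfy
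\begin{equation}\label{gap}
\delta_{lj}\ge\frac{c\kappa}{1+(l_0-|l|)_+}\ge2c_0>0,\qquad
\sum_{|l|<l_0,\ \kappa_{lj}\le2\kappa}\delta_{lj}^{-1}\le C\log\kappa .
\end{equation}
For the second bound, note that the points $\sqrt2\,i$, $0\le i\le l_0$, are $c/l_0$-separated modulo $1$.

Let $\Pi_J$ be the projection onto the angular frequencies $|l|\le l_0-J$. Fix $a>0$ so small that, with $J_0=al_0$,
\begin{equation}\label{forb}
2l^2/\cos^2r\ge(1+a)\kappa^2\qquad\text{near $\supp B$, whenever }|l|>l_0-J_0 .
\end{equation}
For $F\in L^2(S)$ write $F_{lj}=\langle F,\phi_{lj}\rangle$ and $[F]^2=\sum|F_{lj}|^2/\delta_{lj}$, the sum being taken over $\phi_{lj}\notin\mathcal F$.

\emph{A solution operator.} Let $|\lambda^2-\kappa^2|\le c_0$. Call $(l,j)$ \emph{resonant} if $0<|\kappa_{lj}-\kappa|<1/2$. For each $l$ there is at most one resonant pair. Call such a pair \emph{exceptional} if $|l|\le l_0-J_0$ and $\kappa\|B\phi_{lj}\|^2>\delta_{lj}$. Put
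$$
\Gamma F=-\sum_{\text{exceptional}}F_{lj}\frac{B\phi_{lj}}{\|B\phi_{lj}\|^2},\qquad
\mathcal RF=(L_0-\lambda^2)^{-1}(F-\Pi F+B\Gamma F),
$$
where the inverse is taken on $\mathcal F^\perp$. Both operators preserve angular frequencies, and $\|\Gamma F\|^2\le\kappa[F]^2$. The exceptional components of $\mathcal RF$ vanish. Its other resonant components have size at most $2|F_{lj}|/\delta_{lj}$, and the remaining part has squared norm at most $C[F]^2/\kappa$. Therefore
\begin{equation}\label{RF}
\|\mathcal RF\|\le C[F]\le C\|F\|,\qquad
\kappa\|B\Pi_{J_0}\mathcal RF\|^2+\kappa^{-1}\|\Gamma F\|^2\le C[\Pi_{J_0}F]^2,
\end{equation}
with absolute constants. On the angular frequency $l$, the norm of $\mathcal R$ is at most $C(1+(l_0-|l|)_+)/\kappa$.

Let $\e_0$ be small. For $\phi\in\mathcal F$ define $u=\phi+v$ by solving $v=-\mathcal R(Vu)$, and put $g=-\Gamma(Vu)$. Then $v\perp\mathcal F$, and
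\begin{equation}\label{eq}
(L_0+V-\lambda^2)u=Bg+\mathcal M\phi,\qquad\mathcal M\phi=(\kappa^2-\lambda^2)\phi+\Pi Vu .
\end{equation}
Let $\|\phi\|=1$. Since $V\in C^1$, we have $\|v\|\le C\|\mathcal R(V\phi)\|\le C/\kappa$.

\emph{The scattered wave.} Fix a small $\eta>0$. We claim that almost surely, for large $l_0$,
\begin{equation}\label{born}
[\Pi_{J_0/2}V\phi]\le\kappa^{1-s+2\eta}.
\end{equation}
We may assume that $\phi=\phi_{\pm l_0,0}$. Let $|l|\le l_0-J_0/2$ and $|\kappa_{lj}-\kappa|\le a\kappa/4$. The function $y=\sqrt{\cos r}\,\phi_{lj}$ solves
$$
\partial_r^2y+\Big(\kappa_{lj}^2-\frac{2l^2-1/4}{\cos^2r}\Big)y=0 .
$$
On a fixed neighbourhood of $r=0$, the coefficient is comparable to $\kappa^2$ and has bounded logarithmic derivative. So $|\phi_{lj}|\le C$ there. Elsewhere $\phi$ is exponentially small. Thus $\chi\phi\overline{\phi_{lj}}$ is bounded in $L^2$. Its angular frequency is at least $J_0/2$ in modulus, so its norm in $H^{1-s}(M)$ is at most $C\kappa^{1-s}$. Up to a constant, this bounds the standard deviation of the Gaussian variable $(V\phi)_{lj}$. By the Borel--Cantelli lemma, almost surely all these coefficients are at most $\kappa^{1-s+\eta}$ in modulus for large $l_0$, and we sum them using \eqref{gap}. For the other values of $j$ we have $\delta_{lj}\ge c\kappa^2$, while $\|\Pi_{J_0/2}V\phi\|\le C\kappa^{2-s+\eta}$ because $V\in C^{s-2-\eta}$. This proves \eqref{born}.

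Put $H=\kappa^{1-\eta}$. The function $V$ is within $CH^{2-s+\eta}$ of a function with angular frequencies at most $H$. Hence, for $J_0/2\le J\le J_0$,
$$
\|\Pi_JVv\|\le\e_0\|\Pi_{J-H}v\|+CH^{2-s+\eta}\|v\| .
$$
By \eqref{RF} and \eqref{born}, for small $\e_0$ it follows that
$$
[\Pi_JVu]\le\tfrac12[\Pi_{J-H}Vu]+\kappa^{1-s+C\eta}.
$$
After $c\kappa^\eta$ iterations we obtain $[\Pi_{J_0}Vu]\le C\kappa^{1-s+C\eta}$. By \eqref{RF}, this controls $g$, $\Pi_{J_0}u$ and $B\Pi_{J_0}u$.

The remaining part $u'=(I-\Pi_{J_0})u$ satisfies
$$
(L_0-\lambda^2)u'+(I-\Pi_{J_0})Vu'=-(I-\Pi_{J_0})V\Pi_{J_0}u+\mathcal M\phi .
$$
Let $\chi_1(r),\chi_2(r)$ be smooth functions supported in the region where \eqref{forb} holds, with $\chi_2=1$ on $\supp\chi_1$. Pairing the equation with $\chi_1^2u'$, we get
$$
\|\chi_1u'\|\le C\kappa^{-1}\|\chi_2u'\|+C\kappa^{-2}\|\Pi_{J_0}u\|+O(\kappa^{-\infty}).
$$
By iteration, $\|Bu'\|\le C\kappa^{-2}\|\Pi_{J_0}u\|+O(\kappa^{-\infty})$. Altogether, uniformly in $\lambda$ and in unit vectors $\phi$,
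\begin{equation}\label{cost}
\lambda\|Bu\|^2+\lambda^{-1}\|g\|^2\le\e:=\kappa^{2-2s+C\eta}.
\end{equation}

\emph{The choice of the frequency.} Pairing \eqref{eq} with $u$, we find that $|\mathrm{Im}\langle\mathcal M\phi,\phi\rangle|\le\e$ for all unit $\phi\in\mathcal F$. The Hermitian part of $\mathcal M$ depends continuously on $\lambda$. It is positive definite for $\lambda^2=\kappa^2-c_0$ and negative definite for $\lambda^2=\kappa^2+c_0$. Choose $\lambda$ at which it is singular, and a unit vector $\phi$ in its kernel. Then $\|\mathcal M\phi\|\le\e$.

Multiply $u$ by a smooth function of $r$ which equals $1$ on $[-3/5,3/5]$ and is supported in $(-3/4,3/4)$. We get a function $\tilde u$ on $M$ with $\|\tilde u\|\ge1/2$. The commutator term is supported where $b=1$. By Caccioppoli's inequality and \eqref{cost}, its squared norm is at most $C\lambda\e$. Hence
$$
L(\lambda)\tilde u=\sqrt b\,\tilde g+f,\qquad\|\tilde g\|^2\le C\lambda\e,\qquad\|f\|\le\e .
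$$
The identity $\lambda\|\sqrt b\,z\|^2=|\mathrm{Im}\langle L(\lambda)^*z,z\rangle|$ shows that $\lambda\|L(\lambda)^{-1}\sqrt b\|^2\le\|L(\lambda)^{-1}\|$. Therefore
$$
1/2\le C\big(\e\|L(\lambda)^{-1}\|\big)^{1/2}+\e\|L(\lambda)^{-1}\| .
$$
Thus $\|L(\lambda)^{-1}\|\ge c\lambda^{2s-2-C\eta}$ along a sequence $\lambda\to\infty$, where the constant $C$ in the exponent depends only on $s$. Since $\eta$ is arbitrary, the assertion follows from Theorem \ref{BT}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAC92} G. Alberti, L. Ambrosio, P. Cannarsa, \emph{On the singularities of convex functions}, Manuscripta Math. \textbf{76} (1992), 421--435.

\bibitem{AL14} N. Anantharaman, M. L\'eautaud, \emph{Sharp polynomial decay rates for the damped wave equation on the torus}, with an appendix by S. Nonnenmacher, Anal. PDE \textbf{7} (2014), 159--214.

\bibitem{BD08} C. J. K. Batty, T. Duyckaerts, \emph{Non-uniform stability for bounded semi-groups on Banach spaces}, J. Evol. Equ. \textbf{8} (2008), 765--780.

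\bibitem{BT10} A. Borichev, Yu. Tomilov, \emph{Optimal polynomial decay of functions and operator semigroups}, Math. Ann. \textbf{347} (2010), 455--478.

\bibitem{Bu98} N. Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math. \textbf{180} (1998), 1--29.

\bibitem{CST20} R. Chill, D. Seifert, Yu. Tomilov, \emph{Semi-uniform stability of operator semigroups and energy decay of damped waves}, Philos. Trans. Roy. Soc. A \textbf{378} (2020); arXiv:2007.04711.

\bibitem{DKP25} K. Datchev, P. Kleinhenz, A. Prouff, \emph{Geometry of wave damping on the torus}, arXiv:2509.05239.

\bibitem{DJN22} S. Dyatlov, L. Jin, S. Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. \textbf{35} (2022), 361--465.

\bibitem{DZ19} S. Dyatlov, M. Zworski, \emph{Mathematical Theory of Scattering Resonances}, Amer. Math. Soc., 2019.

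\bibitem{ET13} S. Eswarathasan, J. A. Toth, \emph{Averaged pointwise bounds for deformations of Schr\"odinger eigenfunctions}, Ann. Henri Poincar\'e \textbf{14} (2013), 611--637.

\bibitem{Ko01} O. Kovrijkine, \emph{Some results related to the Logvinenko--Sereda theorem}, Proc. Amer. Math. Soc. \textbf{129} (2001), 3037--3047.

\bibitem{LSW21} D. Lafontaine, E. A. Spence, J. Wunsch, \emph{For most frequencies, strong trapping has a weak effect in frequency-domain scattering}, Comm. Pure Appl. Math. \textbf{74} (2021), 2025--2063.

\bibitem{Le96} G. Lebeau, \emph{\'Equation des ondes amorties}, in: Algebraic and Geometric Methods in Mathematical Physics, Kluwer, 1996, 73--109.

\bibitem{Ra76} J. V. Ralston, \emph{On the construction of quasimodes associated with stable periodic orbits}, Comm. Math. Phys. \textbf{51} (1976), 219--242.

\bibitem{RT74} J. Rauch, M. Taylor, \emph{Exponential decay of solutions to hyperbolic equations in bounded domains}, Indiana Univ. Math. J. \textbf{24} (1974), 79--86.

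\bibitem{RSS19} J. Rozendaal, D. Seifert, R. Stahn, \emph{Optimal rates of decay for operator semigroups on Hilbert spaces}, Adv. Math. \textbf{346} (2019), 359--388.

\bibitem{RV16} M. Rudelson, R. Vershynin, \emph{No-gaps delocalization for general random matrices}, Geom. Funct. Anal. \textbf{26} (2016), 1716--1776.

\bibitem{Sm06} H. F. Smith, \emph{Spectral cluster estimates for $C^{1,1}$ coefficients}, Amer. J. Math. \textbf{128} (2006), 1069--1103.

\bibitem{So93} C. D. Sogge, \emph{Fourier Integrals in Classical Analysis}, Cambridge Univ. Press, 1993.

\end{thebibliography}

\end{document}
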